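\documentclass[12pt]{amsart}
\usepackage[a4paper,hmargin=2cm,vmargin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sph}{{\mathrm{sp}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
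\newcommand{\sC}{\mathsf{C}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Exponential time lower bound for Langevin dynamics]{An exponential time lower bound for randomly started Langevin dynamics of pure $p$-spin Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study Langevin dynamics of the spherical pure $p$-spin model from a uniformly random starting point. We prove that at every positive temperature its energy per spin stays below an absolute constant for a time exponential in the dimension. The ground state energy is of order $\sqrt{\ln p}$, so for all large $p$ this confirms a conjecture of Gamarnik, Jagannath and Wein. The bound is optimal up to the value of the constant.

A two point computation shows that after a bounded time the dynamics is spread over as many regions as there are local maxima, up to a factor $e^{CN}$ with $C$ independent of $p$. A contraction argument shows that where the radial derivative exceeds its marginal value, an exponentially long run achieves no more than a bounded number of gradient evaluations.
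\end{abstract}

\section{Introduction}

The spherical pure $p$-spin model is a standard example of a random landscape with exponentially many local maxima. A main reason for counting these maxima is the expectation that they stop local search far below the global maximum. In this paper we prove such a statement on exponential time scales.

Let $p\ge3$ and let $H_N$ be the centered Gaussian homogeneous polynomial on $\R^N$ with
$$\Cov[H_N(\sigma),H_N(\tau)]=N\xi(\sigma\cdot\tau),\qquad \xi(x)=x^p.$$
We write $h=H_N/N$. On the unit sphere $S_{N-1}$ the radial derivative of $h$ is $ph$. The radial derivatives of the local maxima asymptotically fill an interval $[r_\infty,r_0]$, and the number of local maxima with radial derivative close to $r$ is $e^{NI(r)+o(N)}$ for an explicit decreasing function $I$, see \cite{ABC,Sub17,BS}. We only need that
$$r_\infty=2\sqrt{p(p-1)},\qquad I(r_\infty)=\frac12\ln(p-1)-\frac{p-2}{p},$$
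and that the threshold energy and the ground state energy satisfy
$$E_\infty:=\frac{r_\infty}{p}<2,\qquad E_0:=\frac{r_0}{p}=(1+o(1))\sqrt{\ln p}\quad\text{as }p\to\infty.$$

The Langevin dynamics at inverse temperature $\beta>0$ is the diffusion on $S_{N-1}$ given by
\begin{equation}\label{eq: SDE}
d\sigma_t=\beta\nabla_\sph h(\sigma_t)\,dt-\Big(1-\frac1N\Big)\sigma_t\,dt+\sqrt{\frac2N}\,(1-\sigma_t\sigma_t^T)\,dB_t,
\end{equation}
where $B$ is a standard Brownian motion in $\R^N$. It is reversible for $e^{N\beta h(x)}dx$, where $dx$ is the uniform probability measure. Unless stated otherwise, $\sigma_0$ is uniform and independent of $H_N$ and $B$. We prove the following.

\begin{theorem}[Bounded energy for exponential time]\label{thm: main}
There is an absolute constant $C_*$ such that for all $p\ge3$ and $\beta>0$ there is $c=c(p,\beta)>0$ with
$$\lim_{N\to\infty}\P\Big(\sup_{0\le t\le e^{cN}}\frac1NH_N(\sigma_t)\le C_*\Big)=1 .$$
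\end{theorem}

Gamarnik, Jagannath and Wein \cite{GJW} conjectured that Langevin dynamics needs exponential time to come close to the ground state energy. Theorem \ref{thm: main} proves this for all $p$ above an absolute constant and all temperatures. In fact the dynamics reaches only a fraction $O(1/\sqrt{\ln p})$ of the ground state energy. It visits no local maximum with radial derivative in $(C_*p,r_0]$, and this range is all but a vanishing fraction of $[r_\infty,r_0]$ as $p\to\infty$. The order of the bound cannot be improved, since for large $\beta$ the energy gets arbitrarily close to $E_\infty$ in bounded time \cite{Sel23}.

One step of the proof concerns a much larger class of algorithms. For a subspace $V\subset\R^N$ let
$$\cD(V)=V+\spn\{\nabla h(x):x\in V\},$$
and write $\cD^\ell(z)$ for the $\ell$-th iterate of $\cD$ applied to the span of a family of vectors $z$. We call independent $\mathcal N(0,N^{-1}\mathrm{Id})$ vectors which are independent of $H_N$ \emph{Gaussian seeds}. Any method that starts from seeds $z$, forms linear combinations and uses $\ell$ rounds of gradient evaluations has its output in $\cD^\ell(z)$. Gradient ascent and approximate message passing are examples. We write $\P_z$ and $\E_z$ for probability and expectation over the seeds with $H_N$ fixed.

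\begin{theorem}[First order methods are spread out]\label{thm: spread}
There is an absolute constant $C$ with the following property. Fix $p\ge3$ and $m,\ell\ge1$, and let $z=(z_1,\dots,z_m)$ be Gaussian seeds. There are sets $\cZ=\cZ(H_N)$ with $\P(z\in\cZ)\to1$ such that for all $y\in S_{N-1}$
$$\P_z\big(z\in\cZ\text{ and }\cD^\ell(z)\text{ contains a unit vector within distance }p^{-1/2}\text{ of }y\big)\le (C/p)^{N/2}.$$
\end{theorem}

The right hand side is $\exp(-N(I(r_\infty)-O(1)))$. So to leading order in $p$, the output of a first order method is spread over as many caps of radius $p^{-1/2}$ as there are local maxima.

We do not determine the best constant in Theorem \ref{thm: main}, and the theorem gives no information for those $p$ for which $E_0\le C_*$. The picture of Cugliandolo and Kurchan \cite{CK} suggests the following sharp form, which our method does not reach.

\begin{conjecture}
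For every $p\ge3$ and $\varepsilon>0$, Theorem \ref{thm: main} holds with $E_\infty+\varepsilon$ in place of $C_*$, for some $c=c(p,\beta,\varepsilon)>0$.
\end{conjecture}

The closest earlier result is due to Sellke \cite{Sel23}, who proved that the energy stays below $E_\infty$ for times that do not grow with $N$. His proof uses the hardness theorem for Lipschitz algorithms of Huang and Sellke \cite{HS21}. On the same time scale the dynamics finds no stable local maximum \cite{HS25}. These arguments, like those of \cite{GJW}, need the trajectory to be stable under small perturbations, and the stability estimates deteriorate exponentially with the running time. Exponentially small spectral gaps at low temperature were proved in \cite{GJ,BJ}. They show that bottlenecks exist, but they do not bound the energy reached from a random start. In the other direction, annealed Langevin dynamics is known to sample the Gibbs measure in a range of high temperatures \cite{HMRW}.

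Reversibility alone bounds the density of $\sigma_t$ near the threshold energy by about $e^{N\beta E_\infty}$, which is of no use when $\beta$ is large. We use Theorem \ref{thm: spread} to improve this to $(C\beta)^{N/2}$. The factor $\beta^{N/2}$ is compensated by the small volume of the set where the gradient is of thermal size. Hence, for an exponentially long time, every point with small gradient below the threshold that the dynamics visits is typical up to a cost $e^{-CN}$. It remains to control the excursions above $E_\infty$. There the radial derivative exceeds $r_\infty$, so the dynamics contracts in all but boundedly many directions. We show that during an excursion it stays close to a space generated from a fixed subspace and the recent noise by boundedly many gradient evaluations. On such a space the energy is bounded.

Several ingredients are adapted from earlier work. The Gaussian conditioning in Section \ref{sec: exploration} goes back to Bolthausen \cite{Bol}, and Lemma \ref{lem: causal} is a crude relative of the energy bounds for incremental message passing in \cite{EMS}. The computation in Section \ref{sec: two point} is an analogue for pairs of algorithms of the two point Kac-Rice computations of \cite{Sub17,BS}. The bound on violations of the fluctuation-dissipation relation in Section \ref{sec: warm} is that of Cugliandolo, Dean and Kurchan \cite{CDK}. Concavity above $E_\infty$ up to boundedly many directions was used to prove hardness results in \cite{HS25,Sel25}.

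The paper is organized as follows. In Section \ref{sec: exploration} we describe $h$ on the spaces $\cD^\ell(z)$. In Section \ref{sec: two point} we prove Theorem \ref{thm: spread}, and in Section \ref{sec: warm} we deduce the bound on the density. Section \ref{sec: trapping} treats the excursions above the threshold. In Section \ref{sec: main proof} we combine these results to prove Theorem \ref{thm: main}.

\section{First order exploration of the Hamiltonian}\label{sec: exploration}

Throughout $k=p-1$. The letter $C$ denotes absolute constants and $K$ denotes constants depending only on $p$ and $\beta$. Both may change from line to line, and $N$ is always large in terms of all other parameters. An event has \emph{overwhelming probability} if it fails with probability at most $e^{-cN}$, where $c>0$ may depend on all parameters except $N$. We write $\Pi_V$ for the orthogonal projection onto $V$.

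We have $h(x)=\la P,x^{\otimes p}\ra$, where $\sqrt NP$ is a standard Gaussian vector in the space $\Sym^p(\R^N)$ of symmetric tensors. We identify symmetric tensors with homogeneous polynomials in this way, and $|\cdot|$ is the Euclidean norm. By the usual net argument the event
$$\cG_N=\Big\{\max_{S_{N-1}}|h|\le K,\ \max_{S_{N-1}}|\tr\nabla^2h|\le K\sqrt N\Big\}$$
has overwhelming probability. On $\cG_N$ all derivatives of $h$ are bounded by $K$ on the ball of radius $3$, by polarization. Moreover It\^o's formula gives
\begin{equation}\label{eq: Ito}
dh(\sigma_t)=\big(\beta|\nabla_\sph h(\sigma_t)|^2-ph(\sigma_t)+o(1)\big)\,dt+d\mathcal M_t,
\end{equation}
where $\mathcal M$ is a martingale with $d\la \mathcal M\ra_t\le KN^{-1}dt$.

Given orthonormal vectors $e_1,e_2,\dots$ and a multiset $\alpha$ of indices, let $e_\alpha$ be the corresponding symmetrized product, normalized to unit length. We call $\alpha$ a monomial. For $\alpha$ of degree $k$ we put $x^\alpha=\la e_\alpha,x^{\otimes k}\ra$, and we write $x_j=x\cdot e_j$.

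An \emph{exploration} builds an orthonormal frame $e_1,\dots,e_D$ by a finite sequence of steps of the following two kinds. The sequence does not depend on $N$. To \emph{append} a vector means to add the normalization of its component orthogonal to the current frame.
\begin{itemize}
\item \emph{Seed.} Append a vector that is deterministic or a Gaussian seed.
\item \emph{Generation.} Go in a fixed order through all monomials $\alpha$ of degree $k$ in the vectors present at the start of the step that have not been queried before. \emph{Query} each of them, that is, append the contraction $P(e_\alpha,\cdot)\in\R^N$. Call the new frame vector $e_{j(\alpha)}$.
\end{itemize}
Almost surely none of the components vanishes, and we ignore this null set. By polarization, a generation replaces the span $V$ of the frame by $\cD(V)$. Note that $j(\alpha)$ is larger than all indices in $\alpha$.

Let $\iota$ be the partial isometry that maps $e_\alpha$ to $e_{j(\alpha)}$ if $\alpha$ was queried, and to $0$ otherwise. Define the tensor
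\begin{equation}\label{eq: A}
A=\sum_{\alpha\text{ queried}}e_{\alpha\cup\{j(\alpha)\}},\qquad\text{so that}\qquad A(x)=\sqrt p\sum_{\alpha\text{ queried}}x_{j(\alpha)}x^\alpha=\sqrt p\,\la x,\iota x^{\otimes k}\ra .
\end{equation}
With $V$ the span of the final frame, define $\Xi$ by writing the projection of $P$ onto $\Sym^p(V)$ as $A+\Xi$. Let $\cK$ be the span of $\Sym^p(V)$ and of the symmetrized products of $e_\alpha$ with $v$, for queried $\alpha$ and $v\in\R^N$. We state three lemmata and then prove them.

\begin{lemma}[Normal form]\label{lem: normal form}
For every exploration the following holds.
\begin{enumerate}[a)]
\item The coordinates of $\Xi$ in the monomial basis are independent. The one at $\alpha\cup\{j(\alpha)\}$ has the law of $N^{-1/2}\chi_{N-j(\alpha)+1}-1$, those at $\alpha\cup\{j\}$ with $j>j(\alpha)$ vanish, and all others are $\mathcal N(0,1/N)$. In particular $\E e^{N|\Xi|^2/4}$ is bounded in $N$.
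\item Given the seeds, the frame and $\Xi$, the tensor $P$ has the law of $A+\Xi+(1-\Pi_\cK)\tilde P$, where $\tilde P$ is an independent copy of $P$.
\item If all seeds are Gaussian, then the frame is Haar distributed.
\end{enumerate}
\end{lemma}

The next lemma uses the triangular structure of $\iota$. We allow complex vectors, and $\Pi_j$ is the projection onto the span of $e_1,\dots,e_j$.

\begin{lemma}\label{lem: causal}
Let $x$ be a unit vector in the complexification of $V$ and let $q_j=|\Pi_jx|^2$. Suppose that $U=\sum_\alpha U_\alpha e_\alpha$ is a symmetric tensor of degree $k$ such that, for some $a,n>0$,
$$|\Pi_j^{\otimes k}U|^2\le a\,e^{-n(1-q_j)}\qquad\text{for all }j.$$
Then $\sum_{\alpha\text{ queried}}|x_{j(\alpha)}||U_\alpha|\le C\sqrt{a/n}$. In particular
\begin{equation}\label{eq: energy bound}
|h(x)|\le C+|\Xi|\qquad\text{for all }x\in V\text{ with }|x|\le1 .
\end{equation}
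\end{lemma}

The last lemma links the dynamics to explorations. Let
$$b(x)=\phi(|x|)\big(\beta\nabla h(x)-(1+p\beta h(x))x\big),$$
where $\phi$ is a smooth cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Divide $[0,T]$ into $m$ equal intervals. Let $z=(z_1,\dots,z_m)$ be the increments of $B$ over these intervals, normalized to be Gaussian seeds, and let $\bar B_t\in\spn z$ be the piecewise linear interpolation of $\sqrt{2/N}B_t$.

\begin{lemma}\label{lem: discretize}
Let $H_N\in\cG_N$ and let $\sigma_0$ be arbitrary. For $T,\varepsilon>0$ and $m\ge m(T,\varepsilon)$, with overwhelming probability
\begin{equation}\label{eq: discretize}
\sup_{t\le T}|\sigma_t-X_t|\le\varepsilon,\qquad\text{where }X_t=\sigma_0+\int_0^tb(\sigma_s)\,ds+\bar B_t .
\end{equation}
Given $T,\delta>0$, if $\ell$ is large and $\varepsilon$ is small in terms of $p,\beta,T,\delta$, then \eqref{eq: discretize} implies that $\dist(\sigma_t,\cD^\ell(\sigma_0,z))\le\delta$ for all $t\le T$.
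\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{lem: normal form}]
The query of $\alpha$ uses only the projection of $P$ onto the space of symmetrized products of $e_\alpha$ with vectors orthogonal to $e_1,\dots,e_{j(\alpha)-1}$. This space has dimension $N-j(\alpha)+1$, is determined by the earlier steps, and is orthogonal to the spaces used by earlier queries. Given the past, the projection of $\sqrt NP$ onto it is therefore a standard Gaussian vector. Its direction determines $e_{j(\alpha)}$, and its length is an independent $\chi$ variable. On the orthogonal complement of all these spaces, $\sqrt NP$ remains standard Gaussian. This gives a) and b). Part c) follows from rotation invariance.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem: causal}]
For $l\ge0$ let $J_l=\{j: l\le n(1-q_{j-1})<l+1\}$. Considering the smallest element of $J_l$ gives $\sum_{j\in J_l}|x_j|^2\le(l+1)/n$. All indices in $\alpha$ are below $j(\alpha)$, so considering the largest element gives $\sum_{\alpha:j(\alpha)\in J_l}|U_\alpha|^2\le ae^{-l}$. Apply the Cauchy-Schwarz inequality within each $J_l$ and sum over $l$.

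For $U=x^{\otimes k}$ we may take $a=1$ and $n=k$. By \eqref{eq: A} this gives $|A(x)|\le C\sqrt{p/k}$, and \eqref{eq: energy bound} follows.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem: discretize}]
By \eqref{eq: SDE},
$$\sigma_t-X_t=\frac1N\int_0^t\sigma_s\,ds+\Big(\sqrt{\tfrac2N}B_t-\bar B_t\Big)-\sqrt{\tfrac2N}\int_0^t\sigma_s\,(\sigma_s\cdot dB_s).$$
For large $m$, the second term is at most $\varepsilon/3$ on $[0,T]$ with overwhelming probability, by Gaussian concentration. The third term is a vector valued martingale with total quadratic variation $2t/N$. The dimension-free exponential inequality of \cite{KS} gives the same bound for it. This proves \eqref{eq: discretize}.

For the second claim, consider the Picard iterates
$$X^{(0)}_t=\sigma_0+\bar B_t,\qquad X^{(i+1)}_t=\sigma_0+\bar B_t+\int_0^tb(X^{(i)}_s)\,ds.$$
They satisfy $X^{(\ell)}_t\in\cD^\ell(\sigma_0,z)$. Since $b$ is bounded and Lipschitz, \eqref{eq: discretize} gives $|\sigma_t-X^{(\ell)}_t|\le\varepsilon e^{KT}+(KT)^{\ell+1}/\ell!$.
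\end{proof}

\section{A two point estimate for explorations}\label{sec: two point}

In this section we prove Theorem \ref{thm: spread}. It follows from a bound on the probability that two independent explorations of the same Hamiltonian come close to each other.

\begin{lemma}[Two point estimate]\label{lem: two point}
Run the same exploration twice on the same $H_N$ with independent Gaussian seeds. Denote the spans by $V,V'$ and the error tensors by $\Xi,\Xi'$. The probability that $|\Xi|,|\Xi'|\le D^{-1/2}$ and that there are unit vectors $x\in V$, $x'\in V'$ with $|x-x'|^2\le12/p$ is at most $(C/p)^{N/2}$.
\end{lemma}

For independent uniformly distributed subspaces this is elementary. The point is that the common Hamiltonian increases the probability by at most $e^{CN}$, however long the explorations are. This comes from the following deterministic estimate.

\begin{lemma}\label{lem: weighted norm}
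Let $A$ be as in \eqref{eq: A}, and let $\Omega$ be a symmetric operator on $V$ with $0\le\Omega\le1$ and $\det(1-\Omega^2)\ge1/p$. Then $\la A,\Omega^{\otimes p}A\ra\le C$.
\end{lemma}

We write $\fs_n$ for the complete homogeneous symmetric polynomial of degree $n$, so that $\sum_n\fs_n(c_1,c_2,\dots)=\prod_i(1-c_i)^{-1}$.

\begin{proof}[\bf Proof of Lemma \ref{lem: weighted norm}]
Let $c_1\ge c_2\ge\dots$ be the eigenvalues of $\Omega$, and let $c_1,\dots,c_d$ be those larger than $1/4$. Split $V=V_1\oplus V_2$ and $\Omega=\Omega_1\oplus\Omega_2$ accordingly, and put $s=\tr\Omega_2^2$. For a standard complex Gaussian vector $\zeta$ and a symmetric tensor $F$ of degree $n$ we have $\E|F(\zeta)|^2=n!\,|F|^2$. Write $\Omega^{1/2}\zeta=x+y$, where $x$ and $y$ are the independent components in the complexifications of $V_1$ and $V_2$. Let $A_n(x,y)$ be the part of $A(x+y)$ of degree $n$ in $y$. The law of $y$ is invariant under multiplication by a phase, so
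$$p!\,\la A,\Omega^{\otimes p}A\ra=\E|A(x+y)|^2=\sum_{n=0}^p\E|A_n(x,y)|^2 .$$

Fix $x$ and let $\hat x=x/|x|$. Let $\mathcal J_n:\Sym^n(V_2)\to\Sym^k(V)$ be the isometry given by normalized symmetric multiplication with $\hat x^{\otimes(k-n)}$. Then
$$(x+y)^{\otimes k}=\sum_{n=0}^k\binom kn^{1/2}|x|^{k-n}\mathcal J_ny^{\otimes n}.$$
With the pairing extended bilinearly, \eqref{eq: A} gives
\begin{equation}\label{eq: An}
A_n(x,y)=\binom pn^{1/2}|x|^{p-n}\Big(\sqrt{p-n}\,\la\hat x,\iota \mathcal J_ny^{\otimes n}\ra+\sqrt n\,\la y,\iota \mathcal J_{n-1}y^{\otimes(n-1)}\ra\Big).
\end{equation}
The first term is absent for $n=p$ and the second for $n=0$.

Consider the first term. Let $q_j=|\Pi_j\hat x|^2$. For $v\perp\hat x$ we have $|(1-\Pi_j)(a\hat x+v)|^2\ge\frac12|a|^2(1-q_j)-|v|^2$, and therefore
$$\Pi_j\le\frac{1+q_j}2\,\hat x\hat x^*+2(1-\hat x\hat x^*).$$
Hence every unit tensor $Y\in\Sym^n(V_2)$ satisfies
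$$|\Pi_j^{\otimes k}\mathcal J_nY|^2\le2^n\Big(\frac{1+q_j}2\Big)^{k-n}\le2^{n+1}e^{-(p-n)(1-q_j)/2}.$$
Lemma \ref{lem: causal} yields $(p-n)|\la\hat x,\iota \mathcal J_nY\ra|^2\le C2^n$. Since $\Omega_2\le1/4$, it follows that
$$(p-n)\,\E_y|\la\hat x,\iota \mathcal J_ny^{\otimes n}\ra|^2\le C\,n!\,2^{-n}.$$

For the second term let $Q=\Pi_{V_2}\iota \mathcal J_{n-1}$, which is a contraction. Symmetrization does not increase the norm of a tensor, so the Cauchy-Schwarz inequality for the trace gives
$$\E_y|\la y,Qy^{\otimes(n-1)}\ra|^2\le n!\,\tr\big(\Omega_2Q\,\Omega_2^{\otimes(n-1)}Q^*\big)\le n!\sqrt{s\;\fs_{n-1}\big((c_i^2)_{i>d}\big)}.$$
Here $\fs_{n-1}((c_i^2)_{i>d})\le8^{1-n}\prod_{i>d}(1-8c_i^2)^{-1}\le8^{1-n}e^{16s}$. Thus the second term in the bracket of \eqref{eq: An} has mean square at most $Ce^{9s}n!\,2^{-n}$.

Since $\E|x|^{2n}=n!\,\fs_n(c_1,\dots,c_d)$, we arrive at
$$\la A,\Omega^{\otimes p}A\ra\le Ce^{9s}\sum_{n=0}^p2^{-n}\fs_{p-n}(c_1,\dots,c_d)=Ce^{9s}\,\fs_p\big(c_1,\dots,c_d,\tfrac12\big).$$
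If $d=0$, then only $n=p$ contributes and $e^s\le p$, so the bound is $Cp^92^{-p}\le C$.

If $d\ge1$, let $\Lambda=\prod_{i\ge2}(1-c_i^2)^{-1}$ and $\bar c=\max(c_1,\frac12)$. Then $e^s\le\Lambda$. The assumption gives $1-c_1^2\ge\Lambda/p$, so $\Lambda\le p$ and $\bar c^{\,p/2}\le e^{-\Lambda/4}$. Every argument $c$ of $\fs_p$ satisfies $c\le\sqrt{\bar c}\sqrt c$. Also $(1-\sqrt c)^{-1}\le(1-c^2)^{-C}$ for $c\in[\frac14,1)$. Therefore
$$\fs_p\big(c_1,\dots,c_d,\tfrac12\big)\le\bar c^{\,p/2}\,\fs_p\big(1,\sqrt{c_2},\dots,\sqrt{c_d},2^{-1/2}\big)\le Ce^{-\Lambda/4}\prod_{i=2}^d\frac1{1-\sqrt{c_i}}\le Ce^{-\Lambda/4}\Lambda^C .$$
The claim follows since $\Lambda^{C+9}e^{-\Lambda/4}$ is bounded.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem: two point}]
We may assume $p>12$. Condition on the first exploration, with $|\Xi|\le D^{-1/2}$. Let $\P_1$ be the conditional law of the second exploration, which is described by Lemma \ref{lem: normal form} b). Let $\P_0$ be its law when it is run on an independent Hamiltonian.

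Let $Z_j$ be the $D\times j$ matrix of inner products between the first frame and the first $j$ vectors of the second. Stop the second exploration at the first $j$ with
$$\det(1-Z_j^TZ_j)\le12/p .$$
If $x,x'$ as in the statement exist, then it stops, because $1-(x\cdot x')^2\le|x-x'|^2$. The determinant is nonincreasing in $j$. Under $\P_0$ the matrix $Z_D$ is a corner of a Haar orthogonal matrix. Its density is $\det(1-Z^TZ)^{(N-2D-1)/2}$ times a normalizing constant of polynomial size. Hence
\begin{equation}\label{eq: null stop}
\P_0(\text{stop})\le(12/p)^{N/2}e^{o(N)}.
\end{equation}
It remains to bound the likelihood ratio at the stopping step $j$.

Let $W$ be the span of the first $j-1$ vectors of the second frame, and let $c_1\ge c_2\ge\dots$ be the singular values of $Z_{j-1}$. Then $\prod_i(1-c_i^2)>12/p$. All monomials queried up to step $j$ lie in $\Sym^k(W)$. Let $\cK'$ be the span of their symmetrized products with arbitrary vectors. The responses to these queries carry the same information as $Y=\Pi_{\cK'}P$. Put
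$$\Theta=\Pi_{\cK'}\Pi_\cK\Pi_{\cK'},\qquad \bar Y=\Pi_{\cK'}(A+\Xi).$$
We claim that
\begin{equation}\label{eq: Theta}
\|\Theta\|\le\tfrac12\qquad\text{and}\qquad\tr\Theta\le N+O(1).
\end{equation}

For the first bound let $a=(1+\Pi_V)/2$ and $a'=(1+\Pi_W)/2$. Tensors in $\cK$ have at most one factor outside $V$, so each unit tensor in $\cK$ equals $a^{\otimes p}U$ for some $|U|\le2$. The same holds for $\cK'$ and $a'$. Hence $\|\Pi_\cK\Pi_{\cK'}\|\le4\|aa'\|^p$. The inequality $2\|aa'\|\le\|a^2+a'^2\|$ of \cite{BK} and $\|\Pi_V+\Pi_W\|=1+c_1$ give
$$\|aa'\|\le1-\tfrac38(1-c_1)\le1-\frac9{4p}.$$
Since $4e^{-9/4}<\frac12$, the first bound follows.

For the second bound, split $\cK$ and $\cK'$ into their parts in $\Sym^p(V+W)$, which has bounded dimension, and their parts with one factor in $(V+W)^\perp$. This gives $\tr\Theta\le O(1)+N\fs_k$, where $\fs_n$ is evaluated at $(c_i^2)_i$. Every monomial of degree $k$ is a product of monomials of degrees $n$ and $k-n$, so $\fs_k\le\fs_n\fs_{k-n}$. Therefore
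$$p\sqrt{\fs_k}\le\sum_{n=0}^k\frac{\fs_n+\fs_{k-n}}2\le\prod_i(1-c_i^2)^{-1}\le p ,$$
and \eqref{eq: Theta} is proved.

For a fixed space $\cK'$, the vector $Y$ is $\mathcal N(0,N^{-1})$ under $\P_0$ and $\mathcal N(\bar Y,N^{-1}(1-\Theta))$ under $\P_1$. Each query is determined by the seeds and the earlier responses. So the likelihood ratio $L$ of the stopped exploration is a product of ratios of conditional densities. This product equals the ratio of the two Gaussian densities, evaluated for the realized $\cK'$ and $Y$. By \eqref{eq: Theta} and $(1-\Theta)^{-1}\ge1$,
\begin{align*}
\ln L&=-\frac12\ln\det(1-\Theta)-\frac N2\big\la Y-\bar Y,(1-\Theta)^{-1}(Y-\bar Y)\big\ra+\frac N2|Y|^2\\
&\le2N+N\Big(\la Y,\bar Y\ra-\frac12|\bar Y|^2\Big).
\end{align*}

Let $A'$ be the tensor \eqref{eq: A} built from the first $j-1$ vectors of the second frame. Let $F$ be the one additional term contributed by step $j$ if that step is a query, and $F=0$ otherwise. Both lie in $\cK'$. If $|\Xi'|\le D^{-1/2}$, then
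\begin{equation}\label{eq: Y close}
|Y-A'-F|\le D^{-1/2},
\end{equation}
and this event is determined by the stopped exploration. We have $|A|,|A'|\le\sqrt D$, and $\la F,\bar Y\ra-\frac12|\bar Y|^2\le\frac12$ since $|F|\le1$. On \eqref{eq: Y close} we thus get $\ln L\le N(\la A,A'\ra+C)$. Finally, with $Z=Z_{j-1}$, the singular value decomposition and the Cauchy-Schwarz inequality give
$$\la A,A'\ra^2\le\big\la A,((ZZ^T)^{1/2})^{\otimes p}A\big\ra\,\big\la A',((Z^TZ)^{1/2})^{\otimes p}A'\big\ra .$$
Both factors are at most $C$ by Lemma \ref{lem: weighted norm}. Its proof only uses the triangular structure, so it applies to the partial frame as well. Hence $L\le e^{CN}$ on \eqref{eq: Y close}, and the claim follows from \eqref{eq: null stop}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm: spread}]
Explore with the seeds $z$ followed by $\ell$ generations, so that the span is $\cD^\ell(z)$. Let $\cZ_0=\{z:|\Xi|\le D^{-1/2}\}$. By Lemma \ref{lem: normal form}, $\P(z\in\cZ_0)\to1$.

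Given $H_N$ and $z$, let $g(z)$ be the probability that an independent copy $z'$ lies in $\cZ_0$ and that $\cD^\ell(z)$ and $\cD^\ell(z')$ contain unit vectors at distance at most $2p^{-1/2}$. With $C$ from Lemma \ref{lem: two point}, put
$$\cZ=\{z\in\cZ_0:g(z)\le(2C/p)^{N/2}\}.$$
That lemma and Markov's inequality give $\P(z\in\cZ)\to1$. If the event in the theorem contains some $z$, then by the triangle inequality its probability is at most $g(z)\le(2C/p)^{N/2}$.
\end{proof}

\section{A bound on the density of the dynamics}\label{sec: warm}

In this section we compare the law of $\sigma_t$ with the Gibbs weight. Let $\bar\beta=\max(\beta,1)$.

\begin{proposition}[Density bound]\label{prop: warm}
There are $T_*=T_*(p,\beta)$ and events $\cW$ with $\P(\cW)\to1$ such that, for all $t\ge T_*$ and all measurable $\cB\subset S_{N-1}$,
$$\P(\cW,\ \sigma_t\in\cB\mid H_N)\le(C\bar\beta)^{N/2}\int_\cB e^{N\beta(h(x)-E_\infty)}\,dx .$$
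\end{proposition}

For the proof we need the energy to come within $O(1/\beta)$ of $E_\infty$. We use the Cugliandolo-Kurchan equations. They were proved in \cite{BDG} for a soft spherical constraint and hold for \eqref{eq: SDE} by \cite{DS,Sel23}. In our normalization they state the following. Uniformly on compact subsets of $\{0\le s\le t\}$, in probability,
$$h(\sigma_t)\to\sE(t),\qquad\sigma_t\cdot\sigma_s\to\sC(t,s),\qquad\sqrt{2/N}\,\sigma_t\cdot B_s\to2\int_0^s\sR(t,u)\,du .$$
The limits are deterministic and continuous, and $\sC(t,t)=\sR(t,t)=1$. With $\mu(t)=1+p\beta\sE(t)$ they satisfy
\begin{align}
\partial_t\sR(t,s)&=-\mu(t)\sR(t,s)+\beta^2\int_s^t\xi''(\sC(t,u))\sR(t,u)\sR(u,s)\,du,\label{eq: CK R}\\
\partial_t\sC(t,s)&=-\mu(t)\sC(t,s)+\beta^2\int_0^t\xi''(\sC(t,u))\sR(t,u)\sC(u,s)\,du+\beta^2\int_0^s\xi'(\sC(t,u))\sR(s,u)\,du,\notag
\end{align}
where $\sC$ is extended symmetrically. Both $\sC$ and $\sR$ are positive. Indeed, up to the first time $t$ at which one of them vanishes all integrals are nonnegative, so that $\partial_t\sC\ge-\mu\sC$ and $\partial_t\sR\ge-\mu\sR$. Moreover $|\sE(t)|\le C$, by Lemmata \ref{lem: normal form} and \ref{lem: discretize} and \eqref{eq: energy bound}.

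\begin{lemma}\label{lem: energy}
There are times $t_n$ and a number $E\ge E_\infty-1/\beta$ such that $\sE(t_n+\cdot)\to E$ locally uniformly.
\end{lemma}

\begin{proof}
Fix $H_N\in\cG_N$. Let $\rho_s$ be the density of $\sigma_s$, and put
$$\omega_s=N^{-1}\nabla_\sph\ln\rho_s-\beta\nabla_\sph h,\qquad \mathcal I_N(s)=\E|\omega_s(\sigma_s)|^2.$$
The function $\E[\beta h(\sigma_s)-N^{-1}\ln\rho_s(\sigma_s)]$ has derivative $\mathcal I_N(s)$. It is at least $-K$ at $s=0$ and never exceeds $K$. Hence $\int_0^\infty \mathcal I_N\le K$.

Let $\mathcal L=N^{-1}\Delta_\sph+\beta\nabla_\sph h\cdot\nabla_\sph$ be the generator. Integration by parts gives, with all functions evaluated at $\sigma_s$,
$$\E[g\,\mathcal Lf]=-N^{-1}\E[\nabla_\sph f\cdot\nabla_\sph g]-\E[g\,\nabla_\sph f\cdot\omega_s].$$
Taking $g=1$ and $f=h$ shows $|\partial_s\E h(\sigma_s)|\le K\sqrt{\mathcal I_N(s)}$.

Next let $g_i=e^{(t-s)\mathcal L}x_i$ and $\sR_N(t,s)=N^{-1}\sum_i\E[\nabla_\sph g_i\cdot\nabla_\sph x_i]$. By It\^o's formula,
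$$\sqrt{2/N}\,\E[\sigma_t\cdot B_s]=2\int_0^s\sR_N(t,u)\,du,\qquad \partial_s\E[\sigma_t\cdot\sigma_s]=\sum_i\E[g_i\,\mathcal Lx_i]+2\sR_N(t,s).$$
The last expression equals $\sR_N(t,s)-\E[g\cdot\omega_s]$, where $g=(g_i)_i$ has norm at most $1$. So it is within $\sqrt{\mathcal I_N(s)}$ of $\sR_N(t,s)$.

Integrate these bounds, average over $\cG_N$ and let $N\to\infty$. For an interval $J$ put
$$\mathrm{err}(J)=\sup_{s\le t\text{ in }J}\Big(|\sE(t)-\sE(s)|+\Big|1-\sC(t,s)-\int_s^t\sR(t,u)\,du\Big|\Big).$$
By the Cauchy-Schwarz inequality and Fatou's lemma, $\sum_i\mathrm{err}([in,(i+1)n])^2<\infty$ for every $n$. Choose $t_n$ with $\mathrm{err}([t_n,t_n+n])\to0$.

The coefficients in \eqref{eq: CK R} are bounded. So by Gronwall's inequality the functions $\sR(t_n+t,t_n+s)$ are bounded and equicontinuous on compact sets. Along a subsequence, $\sE(t_n+\cdot)$ converges to a constant $E$ and the shifted $(\sC,\sR)$ converge locally uniformly. The limit solves \eqref{eq: CK R} with the constant $\mu=1+p\beta E$, together with $1-\sC(t,s)=\int_s^t\sR(t,u)\,du$. This Volterra system has a unique solution. Since the system is invariant under time shifts, the solution depends only on $t-s$.

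As functions of $t-s$, the limits are nonnegative and satisfy
$$\sC'=-\sR,\qquad \sR'=-\mu\sR-\beta^2(\xi'\circ\sC)'*\sR,\qquad \sC(0)=\sR(0)=1 .$$
Hence $\chi=\int_0^\infty\sR\in(0,1]$ and $\sC(\infty)=1-\chi$. The second equation shows that $\sR'$ is integrable, so $\sR(\infty)=0$. Integrating it over $[0,\infty)$ gives
$$\mu=\frac1\chi+\beta^2p\big(1-(1-\chi)^k\big).$$
Since $(1-\chi)^k\le(1+k\chi)^{-1}$, we obtain
$$\mu+k\ge\frac{1+k\chi}\chi+\beta^2pk\frac{\chi}{1+k\chi}\ge2\beta\sqrt{pk}=p\beta E_\infty .$$
As $\mu+k=p+p\beta E$, this is the claim.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop: warm}]
The event $\cW$ will not depend on the noise after time $T_*$. Since $e^{N\beta h}dx$ is invariant, it then suffices to treat $t=T_*$. If $\beta$ is below an absolute constant $\beta_0$, take $T_*=0$ and $\cW=\{h(\sigma_0)\ge-1\}$.

Let $\beta>\beta_0$ and $\tau=1/(p\beta)$. By Lemma \ref{lem: energy} there is $T_1$ such that, with $T_*=T_1+\tau$ and with probability tending to one,
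\begin{equation}\label{eq: W1}
h(\sigma_{T_*})\ge E_\infty-\frac2\beta,\qquad h(\sigma_{T_*})-h(\sigma_{T_1})\le\frac1\beta,\qquad \sup_{T_1\le t\le T_*}h(\sigma_t)\le C .
\end{equation}
By \eqref{eq: Ito} we then have $\beta^2\int_{T_1}^{T_*}|\nabla_\sph h(\sigma_t)|^2dt\le C$ with probability tending to one. This has two consequences, again with probability tending to one. First, by \eqref{eq: SDE} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq: W2}
|\sigma_{T_*}-\sigma_{T_1}|\le C\sqrt\tau\le\tfrac12p^{-1/2},
\end{equation}
where the last step fixes $\beta_0$. Second, the Girsanov density of the path on $[T_1,T_*]$ with respect to the dynamics with $\beta=0$ is at most $e^{CN}$.

Write $\sigma_0=z_0/|z_0|$ with a Gaussian seed $z_0$, and let $z$ consist of $z_0$ and the increments of $B$ on $[0,T_1]$. Choose $m$ and $\ell$ by Lemma \ref{lem: discretize}, and let $\cZ$ be as in Theorem \ref{thm: spread}. With probability tending to one, $z\in\cZ$ and $\sigma_{T_1}$ is within $\frac12p^{-1/2}$ of a unit vector of $\cD^\ell(z)$. Call this event $\cW_1$, and let $\cW$ be its intersection with all the events above.

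The transition density at time $\tau$ of the dynamics with $\beta=0$ is at most $(C/\tau)^{N/2}$. To see this, recall the Li-Yau inequality \cite{LY} for positive solutions of $\partial_tu=\Delta_\sph u$:
$$u(x,t)\le2^{N/2}e^{d(x,y)^2/(4t)}u(y,2t).$$
Apply it with $t=\tau/N$ and average over $y$ in the cap of radius $\sqrt\tau$ around $x$.

By the Markov property at time $T_1$, the bound on the Girsanov density and \eqref{eq: W2}, the density of $\sigma_{T_*}$ on $\cW$ at a point $y$ is at most
$$e^{CN}(C/\tau)^{N/2}\;\P\big(\cW_1,\ |\sigma_{T_1}-y|\le\tfrac12p^{-1/2}\ \big|\ H_N\big).$$
By Theorem \ref{thm: spread} this is at most $(C/(\tau p))^{N/2}=(C\beta)^{N/2}$. By \eqref{eq: W1} the density vanishes unless $e^{N\beta(h(y)-E_\infty)}\ge e^{-2N}$. This proves the claim.
\end{proof}

\section{Trapping above the threshold}\label{sec: trapping}

In this section we bound the energy gained during an excursion above the threshold, in terms of how atypical its starting point is.

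\begin{proposition}[Trapping]\label{prop: trapping}
Let $T_0>0$ and $\Delta\ge1$. There are $c>0$ and an exploration, which begins with a deterministic seed $x$ followed by a generation and whose other seeds are Gaussian, such that the following holds for $H_N\in\cG_N$. Call $x\in S_{N-1}$ \emph{regular} if this exploration satisfies
$$\E_z\,e^{N|\Xi|^2/4}\le e^{\Delta N}.$$
If the dynamics starts at a regular point, then with probability at least $1-e^{-2cN}$ we have $h(\sigma_t)\le C+3\sqrt\Delta$ for every $t\le e^{cN}$ such that
\begin{equation}\label{eq: above}
h(\sigma_s)\ge E_\infty-\frac1{2p\beta}\qquad\text{whenever }T_0\le s\le t .
\end{equation}
\end{proposition}

Put $\gamma=1/(2\beta)$. We use small parameters $\delta,\varepsilon$ and large parameters $\ell,T,M,m,M',n$. They are chosen in the order $\delta,\ell,T,\varepsilon,M,m,M',n$. Put $\eta=\varepsilon^2/32$.

After the seed $x$ and one generation, the exploration consists of $n$ identical \emph{stages}. A stage that starts from a frame with span $V$ has three parts.
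\begin{enumerate}[(i)]
\item Append $m$ Gaussian seeds $z$ and perform $\ell$ generations. The span is then $W(z):=\cD^\ell(V+\spn z)$.
\item Append $m$ Gaussian seeds $z'$, giving a span $U_0$. Perform $2M$ generations, giving spans $U_1\subset\dots\subset U_{2M}$.
\item Append one Gaussian seed $z''$ and perform $M'$ generations.
\end{enumerate}
Note that $W(z')\subset U_\ell$. Later $z$ and $z'$ will be the noise of the dynamics in the current and in the previous time block. Let $\Xi_{\rm st}$ be the part of $\Xi$ on the monomials whose largest index was added during the stage.

The proof of Proposition \ref{prop: trapping} rests on three lemmata. The first finds a subspace that already contains what is atypical about the landscape near $x$.

\begin{lemma}\label{lem: saturation}
Let $n\ge2\Delta/\eta$ and let $x$ be regular. There is a stage, and a choice of the seeds of all earlier stages, such that the restriction of $\Xi$ to the span $V$ at the start of this stage has norm at most $3\sqrt\Delta$, and
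\begin{equation}\label{eq: saturation}
\P_{z,z',z''}(|\Xi_{\rm st}|>\varepsilon)\le e^{-3\eta N}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_i$ be the value of $N|\Xi_{\rm st}|^2/8$ in stage $i$. Let $\varphi_i\ge1$ be the conditional expectation of $e^{Y_i}$ given the seeds of the earlier stages. Let $\mathbb Q$ be the law of the seeds tilted by $\prod_ie^{Y_i}/\varphi_i$. Then
$$\E_{\mathbb Q}\prod_i\varphi_i=\E_ze^{\sum_iY_i}\le e^{\Delta N},\qquad\E_{\mathbb Q}\,e^{N|\Xi|^2/8}\le\E_ze^{N|\Xi|^2/4}\le e^{\Delta N}.$$
By Markov's inequality there are seeds for which both $\prod_i\varphi_i$ and $e^{N|\Xi|^2/8}$ are at most $3e^{\Delta N}$. For these seeds $|\Xi|\le3\sqrt\Delta$, and $\varphi_i\le e^{2\Delta N/n}\le e^{\eta N}$ for some $i$. Since $\varepsilon^2/8=4\eta$, Markov's inequality gives \eqref{eq: saturation} for stage $i$.
\end{proof}

From now on we fix this $V$, which contains $x$, and consider only the stage that starts from it. Call a pair $(z,z')$ \emph{good} if
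$$\P_{z''}(|\Xi_{\rm st}|>\varepsilon)\le e^{-\eta N}.$$
By \eqref{eq: saturation} a pair is good with probability at least $1-e^{-2\eta N}$. The restriction of $\Xi_{\rm st}$ to $U_{2M}$ does not depend on $z''$, so for a good pair it has norm at most $\varepsilon$. By \eqref{eq: energy bound}, a good pair satisfies
\begin{equation}\label{eq: energy on U}
|h|\le C+3\sqrt\Delta\qquad\text{on the unit ball of }U_{2M}.
\end{equation}
The second lemma says that the Hessian has no outlying eigenvalues outside the explored space.

\begin{lemma}\label{lem: no outliers}
Let $p^2\varepsilon<\gamma/4$, and let $M'$ be large in terms of $p,\beta,\varepsilon$. If $(z,z')$ is good, $1\le g\le2M$, $y\in U_{g-1}$ with $|y|\le1$, and $w\perp U_g$, then
$$\la w,\nabla^2h(y)w\ra\le(r_\infty+\gamma/2)|w|^2 .$$
\end{lemma}

\begin{proof}
Let $Q$ be the compression of $\nabla^2h(y)$ to $U_g^\perp$, so that $\|Q\|\le K$. Suppose that $Q$ has a unit eigenvector $w$ with eigenvalue above $r_\infty+\gamma/2$. The event $\{|z''\cdot w|\ge\sqrt\eta,\ |z''|\le2\}$ has probability $e^{-\eta N/2+o(N)}$. Since the pair is good, this event contains a $z''$ with $|\Xi_{\rm st}|\le\varepsilon$.

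Let $v$ be the normalization of $(K+Q)^{M'}\Pi_{U_g^\perp}z''$. It is orthogonal to $U_g$ and lies in the span at the end of the stage. For large $M'$ the power method gives $\la v,Qv\ra>r_\infty+\gamma/4$.

On the other hand, $\iota$ maps every monomial with a factor outside $U_g$ into $U_g^\perp$. So by \eqref{eq: A},
$$\la v,\nabla^2A(y)v\ra=2k\sqrt p\,\big\la v,\iota\,\mathrm{sym}(y^{\otimes(k-1)}\otimes v)\big\ra\le2\sqrt{pk}=r_\infty ,$$
because the symmetrized tensor has norm at most $k^{-1/2}$. As $v\perp V$, the only part of $\Xi$ that contributes to $\la v,Qv\ra$ is $\Xi_{\rm st}$. It contributes at most $p^2\varepsilon<\gamma/4$, which is a contradiction.
\end{proof}

We now define a quadratic form that measures how much a vector depends on the old seeds $z'$ and on late generations. Give each frame vector $e_j\in U_{2M}$ a weight $n_j$ as follows. The vectors spanning $V$ and those coming from the seeds $z$ have weight $0$. Those coming from the seeds $z'$ have weight $\ell$. For the queries of the stage put
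$$n_{j(\alpha)}=1+\sum_{i\in\alpha}n_i,$$
where indices are counted with multiplicity. Every monomial queried in a generation contains a vector added since the start of the previous generation. Hence
\begin{equation}\label{eq: weights}
n_j\ge\ell\ \text{ if }e_j\perp W(z),\qquad n_j\ge M\ \text{ if }e_j\perp U_M,\qquad n_j\le\bar n\ \text{ if }e_j\in U_\ell,
\end{equation}
where $\bar n\ge\ell$ depends only on $p$ and $\ell$. Let $\Gamma_s$ be the symmetric operator on $\R^N$ with $\Gamma_se_j=e^{-sn_j}e_j$ for $e_j\in U_{2M}$ and $\Gamma_s=0$ on $U_{2M}^\perp$. Put $s_0=\delta^2/\bar n$.

\begin{lemma}[Contraction]\label{lem: contraction}
Let $M^{-1/2}+e^{-s_0M}\le\varepsilon$, let $(z,z')$ be good and let $s_0\le s\le1/\ell$. For $\sigma\in S_{N-1}$ and $u=\la\sigma,(1-\Gamma_s)\sigma\ra$ we have
$$\la(1-\Gamma_s)\sigma,\nabla h(\sigma)\ra\le(r_\infty+\gamma/2)\,u+K\big(u^{3/2}+\ell^{-1/2}+\varepsilon\big).$$
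\end{lemma}

\begin{proof}
Choose $g\in(M,2M]$ such that the component of $\sigma$ in $U_g\cap U_{g-1}^\perp$ has norm at most $M^{-1/2}$. Put
$$y=\Pi_{U_{g-1}}\sigma,\qquad w=\Pi_{U_g^\perp}\sigma,\qquad v=(1-\Gamma_s)y,\qquad u_1=\la y,v\ra .$$
By \eqref{eq: weights}, $\sigma$ is within $\varepsilon$ of $y+w$, the vector $(1-\Gamma_s)\sigma$ is within $\varepsilon$ of $v+w$, and $u_1+|w|^2\le u+\varepsilon$. Also $|v|^2\le u_1$. Both $\nabla h(y)$ and $\nabla^2h(y)v$ lie in $U_g$, so they are orthogonal to $w$. Taylor expansion around $y$ therefore gives
$$\la(1-\Gamma_s)\sigma,\nabla h(\sigma)\ra\le\la v,\nabla h(y)\ra+\la w,\nabla^2h(y)w\ra+K(u^{3/2}+\varepsilon).$$
Lemma \ref{lem: no outliers} bounds the second term. Since $v\perp V$, the first term is at most $\la v,\nabla A(y)\ra+p\varepsilon$. It remains to show that
\begin{equation}\label{eq: ideal contraction}
\la v,\nabla A(y)\ra\le r_\infty u_1+K\big(u_1^{3/2}+\sqrt s\big).
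\end{equation}

Let $a_j=1-e^{-sn_j}$, so that $u_1=\sum_ja_jy_j^2$. For $\alpha=\{i_1,\dots,i_k\}$ put
$$\nu_\alpha=\sum_ra_{i_r},\qquad \kappa_\alpha=\sum_{r<r'}a_{i_r}a_{i_{r'}},\qquad \pi_\alpha=1-\prod_r(1-a_{i_r}).$$
For any function $f$ of monomials, the sum of $(y^\alpha)^2f(\alpha)$ over all $\alpha$ equals $\sum_{i_1,\dots,i_k}y_{i_1}^2\cdots y_{i_k}^2f(\{i_1,\dots,i_k\})$. As $|y|\le1$, this gives
$$\sum_\alpha(y^\alpha)^2\nu_\alpha\le ku_1,\qquad\sum_\alpha(y^\alpha)^2\kappa_\alpha\le k^2u_1^2 .$$
For $\alpha$ queried during the stage, the definition of the weights gives
$$\pi_\alpha\le a_{j(\alpha)}\le s+\nu_\alpha.$$
Moreover $\pi_\alpha\ge\nu_\alpha-\kappa_\alpha$ and $\pi_\alpha\ge\nu_\alpha/k$, so that $\nu_\alpha^2\le\pi_\alpha(\nu_\alpha+k\kappa_\alpha)$.

Now differentiate \eqref{eq: A} in the direction $v=(a_jy_j)_j$. Only queries made during the stage contribute, and the Cauchy-Schwarz inequality yields
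\begin{align*}
\la v,\nabla A(y)\ra&=\sqrt p\sum_\alpha y_{j(\alpha)}\,y^\alpha\,(a_{j(\alpha)}+\nu_\alpha)\\
&\le\sqrt p\sum_\alpha\sqrt{a_{j(\alpha)}}\,|y_{j(\alpha)}|\,|y^\alpha|\big(\sqrt{s+\nu_\alpha}+\sqrt{\nu_\alpha+k\kappa_\alpha}\big)\\
&\le\sqrt{pu_1}\,\Big(\sqrt{s+ku_1}+\sqrt{ku_1+k^3u_1^2}\Big).
\end{align*}
Since $r_\infty=2\sqrt{pk}$, this implies \eqref{eq: ideal contraction}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop: trapping}]
Divide time into an initial block $[0,T_0]$ and subsequent blocks of length $T$. Let $z^0,z^1,\dots$ be the families of $m$ normalized increments of $B$ in these blocks. The subspace $V$ depends only on $H_N$ and $x$, so these families are independent Gaussian seeds given $V$.

Take $m$ large and $c$ small. By a union bound, with probability at least $1-e^{-2cN}$ the following holds for all blocks up to time $e^{cN}$: the pair $(z^i,z^{i-1})$ is good, and \eqref{eq: discretize} holds within the block. We work on this event. We show by induction that, as long as \eqref{eq: above} holds,
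\begin{equation}\label{eq: induction}
\text{at the end of block $i$ the dynamics is within distance $\delta$ of }W(z^i).
\end{equation}
For large $\ell$ and small $\varepsilon$, Lemma \ref{lem: discretize} shows that this is true throughout block $0$.

Consider block $i\ge1$, with time shifted to $[0,T]$. Use the stage with $(z,z')=(z^i,z^{i-1})$, and let $X_t$ be as in \eqref{eq: discretize}. Define
$$s(t)=s_0e^{\theta t},\qquad\theta=\frac1T\ln\frac1{\ell s_0},\qquad u_t=\la X_t,(1-\Gamma_{s(t)})X_t\ra ,$$
so that $s(t)$ runs from $s_0$ to $1/\ell$. By \eqref{eq: weights} we have $1-\Gamma_{s_0}\le\delta^2$ on $U_\ell\supset W(z^{i-1})$. The induction hypothesis therefore gives $u_0\le2\delta^2$.

The noise $\bar B_t$ lies in $\spn z^i$, where $1-\Gamma_s$ vanishes, so it does not contribute to $u_t'$. Since $re^{-r}\le1/e$, we have $\|\frac d{dt}\Gamma_{s(t)}\|\le\theta/e$. Finally, \eqref{eq: above} says that $1+p\beta h(\sigma_t)\ge\beta(r_\infty+\gamma)$. Lemma \ref{lem: contraction} and $\beta\gamma=\frac12$ now give
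$$u_t'\le2\la(1-\Gamma_{s(t)})X_t,b(\sigma_t)\ra+\theta\le-\tfrac12u_t+K\big(u_t^{3/2}+\ell^{-1/2}+\varepsilon\big)+\theta .$$
Choose $\delta$ with $2K\delta\le\frac14$. Then choose $\ell$, $T\ge20$ and $\varepsilon\le\delta/2$, in this order, such that $K(\ell^{-1/2}+\varepsilon)+\theta\le\delta^2/100$. This is possible because $s_0$ depends only on $p,\delta,\ell$. We obtain
$$u_t'\le-\frac{u_t}4+\frac{\delta^2}{100}\qquad\text{as long as }u_t\le4\delta^2 .$$
Hence $u_t\le2\delta^2$ for as long as \eqref{eq: above} holds. If it holds in the whole block, then $u_T\le\delta^2/8$. By \eqref{eq: weights}, $1-\Gamma_{1/\ell}\ge\frac12$ on $W(z^i)^\perp$. So $X_T$ is within $\delta/2$ of $W(z^i)$, and \eqref{eq: induction} follows.

Since $\Gamma_s=0$ on $U_{2M}^\perp$, the bound $u_t\le2\delta^2$ also shows that $\sigma_t$ stays within $2\delta$ of the space $U_{2M}$ of a good pair. The same is true in block $0$, because $W(z^0)$ is contained in the space $U_{2M}$ of the pair $(z^1,z^0)$. The function $h$ is $K$-Lipschitz, so for small $\delta$ the claim follows from \eqref{eq: energy on U}.
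\end{proof}

\section{Proof of the main result}\label{sec: main proof}

\begin{proof}[\bf Proof of Theorem \ref{thm: main}]
Let $T_*$ and $\cW$ be as in Proposition \ref{prop: warm}. Consider the sets
\begin{align*}
\cC&=\{x\in S_{N-1}:h(x)\le E_\infty,\ \beta|\nabla_\sph h(x)|^2\le4p\},\\
\cC'&=\{x\in S_{N-1}:h(x)\le E_\infty+1/\beta,\ \beta|\nabla_\sph h(x)|^2\le5p\}.
\end{align*}

We first show that the dynamics is above the threshold unless it has recently visited $\cC$. Let $a=\min(1,1/(2p\beta))$ and $T_2=K+3$, where $K$ is the bound on $|h|$ in $\cG_N$. For small $c$, the following holds up to time $e^{cN}$ with probability tending to one. The martingale in \eqref{eq: Ito} varies by at most $a$ on every interval of length $T_2$. Moreover, $\sigma_s\in\cC$ implies $\sigma_{s'}\in\cC'$ whenever $|s-s'|\le1/N$.

At points outside $\cC$ with $h\le E_\infty$, the drift in \eqref{eq: Ito} is at least $p$. Suppose that the path avoids $\cC$ during $[s-T_2,s]$. It cannot satisfy $h\le E_\infty$ throughout this interval, since $h$ would then increase by at least $pT_2-1>K+2$. After the last time at which $h\ge E_\infty$, the energy drops by at most $a$. Hence
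\begin{equation}\label{eq: avoid}
\text{if the path avoids $\cC$ during }[s-T_2,s],\text{ then }h(\sigma_s)\ge E_\infty-\frac1{2p\beta}.
\end{equation}

Next we show that the visits to $\cC'$ take place at regular points. Apply Proposition \ref{prop: trapping} with $T_0=T_*+T_2+1$ and with a constant $\Delta$ chosen below. Let $\cB$ be the set of points of $\cC'$ that are not regular.

For a fixed $x$, the coordinate of $\Xi$ that belongs to the first query is $p^{-1/2}|\nabla_\sph h(x)|-1$. By Lemma \ref{lem: normal form} it has the law of $N^{-1/2}\chi_{N-1}-1$ and is independent of the other coordinates. If $\beta\ge5$, the event $\beta|\nabla_\sph h(x)|^2\le5p$ has probability at most $(C/\beta)^{N/2}$, and on it this coordinate is at most $1$ in absolute value. If $\beta<5$, we simply drop the event. In both cases Markov's inequality and Lemma \ref{lem: normal form} give
$$\P(x\in\cB)\le e^{-\Delta N}\,\E\big[e^{N|\Xi|^2/4};\ \beta|\nabla_\sph h(x)|^2\le5p\big]\le e^{-\Delta N}(C/\bar\beta)^{N/2}.$$
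The size of the exploration enters only through a factor that is bounded in $N$, so $C$ is absolute. After enlarging $C$, the same bound holds for the volume of $\cB$ with probability tending to one.

Since $\beta(h-E_\infty)\le1$ on $\cB$, Proposition \ref{prop: warm} now gives
$$\P(\cW,\ \sigma_t\in\cB\mid H_N)\le e^{(C-\Delta)N}\qquad\text{for all }t\ge T_* .$$
We choose $\Delta=C+1$, which is an absolute constant. Call the elements of $T_*+N^{-1}\{0,1,2,\dots\}$ up to $e^{cN}$ \emph{grid times}. For small $c$, union bounds and the Markov property show that the following holds with probability tending to one.
\begin{itemize}
\item The point $\sigma_0$ is regular, by Lemma \ref{lem: normal form} and Markov's inequality.
\item At no grid time is the dynamics in $\cB$.
\item If $s$ is $0$ or a grid time and $\sigma_s$ is regular, then the conclusion of Proposition \ref{prop: trapping} holds for the path $(\sigma_{s+t})_{t\ge0}$.
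\end{itemize}

Assume all of the above and let $t\le e^{cN}$. If the path does not visit $\cC$ during $[T_*,t]$, put $s=0$. Otherwise let $s$ be the last grid time not after the last such visit. In the second case $\sigma_s\in\cC'\setminus\cB$. So in both cases $\sigma_s$ is regular, and the path avoids $\cC$ during $[s+T_*+1,t]$. By \eqref{eq: avoid}, the path started at time $s$ satisfies \eqref{eq: above} up to time $t$. Proposition \ref{prop: trapping} gives
$$h(\sigma_t)\le C+3\sqrt\Delta=:C_*,$$
which proves the theorem.
\end{proof}

\end{document}
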